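\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\F{\mathbb F_p}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\fH{\mathfrak H}\def\Ga{\Gamma}\def\De{\Delta}\def\La{\Lambda}
\def\Mod{\operatorname{Mod}}\def\Sp{\operatorname{Sp}}\def\rk{\operatorname{rk}}
\def\lra{\longrightarrow}

\title{Mod $p$ Homology Growth of the Moduli of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that along cofinal chains of subgroups of $p$-power index, the mod $p$ homology of a mapping class group grows linearly in the middle dimension of the moduli of curves, and sublinearly in every other degree. This establishes the pro-$p$ analogue of Singer's conjecture for mapping class groups in all genera. It follows from a generic vanishing theorem for perverse $\F$-sheaves, which also applies to all smooth closed subvarieties of the moduli, such as the strata of differentials.
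\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

The homology of the moduli $\cM_{g,n}$ of smooth pointed curves, and of its finite covers, is largely unknown outside the stable range. A more accessible question is how this homology grows with the degree of the cover. We study this question with coefficients in $\F$. In other words, we look for the limits of
\begin{equation}\label{Eqn:growth}
\frac{\dim H_i(\Ga_j;\F)}{[\Mod_{g,n}:\Ga_j]},
\end{equation}
where $\Mod_{g,n}$ is the pure mapping class group, $2g-2+n>0$, and the subgroups $\Ga_j$ of finite index decrease to the trivial group.

With rational coefficients, the answer is known. By L\"uck's theorem~\cite{Lu1}, the limits along normal subgroups are the $L^2$-Betti numbers. By the work of Gromov~\cite{Gr} and McMullen~\cite{Mc}, these vanish outside the middle dimension $3g-3+n$, just as Singer's conjecture predicts for closed aspherical manifolds. It was conjectured that such limits do not depend on the coefficient field; see~\cite{BLLS,Lu2}. However, Avramidi, Okun, and Schreve~\cite{AOS1,AOS2} found groups, and closed aspherical manifolds, for which they do.

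For the mapping class group of a closed surface of genus $g$, Ab\'ert, Bergeron, Fr\k{a}czyk, and Gaboriau~\cite{ABFG} proved that (\ref{Eqn:growth}) tends to zero for $i\le 2g-2$. By Harer~\cite{Har}, torsion-free subgroups have no homology above degree $4g-5$. To our knowledge, for $g\ge3$ the limits in the range $2g-1\le i\le 4g-5$ were not known for any chain.

A \textsf{$p$-chain} in a finitely generated group $\Ga$ is a decreasing sequence of normal subgroups of $p$-power index. It is \textsf{cofinal} if every normal subgroup of $p$-power index contains one of its terms. An example is the derived $p$-series
$$\Ga_0=\Ga,\qquad \Ga_{j+1}=\Ga_j^p\,[\Ga_j,\Ga_j].$$
Let $\Mod_{g,n}[p]$ be the subgroup acting trivially on the first $\F$-homology of the punctured surface. It is residually $p$ by~\cite{Pa}, so the chains below have trivial intersection. Our main result determines the growth in every degree.

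\begin{thm}\label{Thm:Main}
Let $p$ be a prime, $\Ga\subset\Mod_{g,n}[p]$ a subgroup of finite index, and $(\Ga_j)$ a cofinal $p$-chain in $\Ga$. Then
$$
\lim_{j\to\infty}\frac{\dim H_i(\Ga_j;\F)}{[\Mod_{g,n}:\Ga_j]}=
\begin{cases}|\chi(\cM_{g,n})|&\text{if } i=3g-3+n,\\ 0&\text{otherwise},\end{cases}
$$
where $\chi(\cM_{g,n})\neq0$ is the orbifold Euler characteristic computed in~\cite{HZ}.
\end{thm}

The constant sheaf plays no special role here. Let $\cT$ be the Teichm\"uller space. For a torsion-free subgroup $\Ga$ of finite index, $M(\Ga)=\cT/\Ga$ is a smooth quasi-projective variety.

\begin{thm}\label{Thm:Perverse}
In the setting of Theorem~\ref{Thm:Main}, assume $\Ga$ is torsion-free. For every perverse $\F$-sheaf $P$ on $M(\Ga)$,
$$
\lim_{j\to\infty}\frac{\dim H^i(M(\Ga_j),P)}{[\Ga:\Ga_j]}=
\begin{cases}\chi(M(\Ga),P)&\text{if } i=0,\\ 0&\text{otherwise}.\end{cases}
$$
\end{thm}

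In \S\ref{Sec:Groups}, we recall two facts about $p$-covers and construct a $p$-chain of Prym level subgroups. In \S\ref{Sec:Siegel}, we prove a version of Theorem~\ref{Thm:Perverse} on the moduli of abelian varieties; see Theorem~\ref{Thm:Siegel}. Proposition~\ref{Prp:Finite} shows that a finite cover of $\cM_{g,n}$ is finite over such a moduli. Both theorems then follow from Proposition~\ref{Prp:Comparison}, which also gives a rate of convergence at the Prym levels.

We record two consequences.

\begin{crl}\label{Crl:Cofinal}
For each prime $p$, the conclusion of Theorem~\ref{Thm:Main} holds along some chain of normal subgroups of $\Mod_{g,n}$ that is cofinal among all subgroups of finite index. Along this chain and along those of Theorem~\ref{Thm:Main}, the minimal number of generators of the $p$-primary torsion of $H_i(\Ga_j;\Z)$ is $o([\Mod_{g,n}:\Ga_j])$ for every $i$.
\end{crl}

\begin{crl}\label{Crl:Sub}
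In the setting of Theorem~\ref{Thm:Perverse}, let $X\to M(\Ga)$ be a finite morphism from a smooth variety of pure dimension $e$. Let $X_j$ and $\widetilde X$ be the pullbacks of $X$ to $M(\Ga_j)$ and $\cT$. Then
$$
\lim_{j\to\infty}\frac{\dim H_i(X_j;\F)}{[\Ga:\Ga_j]}=b_i^{(2)}(\widetilde X;\Ga)=
\begin{cases}(-1)^e\chi(X)&\text{if } i=e,\\ 0&\text{otherwise}.\end{cases}
$$
This applies in particular to the preimage in $M(\Ga)$ of any component of a projectivized stratum of holomorphic or meromorphic $k$-differentials.
\end{crl}

We stress what is not proved. We do not treat arbitrary chains with trivial intersection, and we do not bound the order of the torsion. In its range of degrees, \cite{ABFG} does both. See Remark~\ref{Rmk:Open}.

The argument rests on the following earlier work. Scholze~\cite{S4} proved that Siegel varieties become perfectoid at infinite level. He deduced a vanishing theorem for completed cohomology, and from it, by duality, bounds conjectured by Calegari and Emerton~\cite{CE}. Reinecke~\cite{Re} extended the vanishing to constructible sheaves and applied it to the moduli of curves with abelian level structures, through the Torelli map. That map is not proper, and this prevents it from yielding Theorem~\ref{Thm:Main}; see \S\ref{Subsec:Example}. We use instead the Jacobians of covers that detect all nodes, an idea of Looijenga~\cite{Lo}, and we show that the boundary then contributes negligibly for every constructible complex.

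In related work, Arapura and Patel~\cite{AP} prove by other means that perverse sheaves on the moduli of curves and of abelian varieties have non-negative Euler characteristics. The strategy of combining a one-sided vanishing theorem with duality was used by Bhatt, Schnell, and Scholze~\cite{BSS} for generic vanishing on an abelian variety.

\medskip
\noindent\textbf{Convention.}
From now on $p$, $g$, and $n$ are fixed, and we write $\Mod$ for $\Mod_{g,n}$. Varieties are complex and quasi-projective. Sheaves on them have coefficients in $\F$ and are constructible for algebraic stratifications; $D^b_c$ is the corresponding bounded derived category. Pullbacks to covers are not displayed. We write $h^i$ and $h^i_c$ for the dimensions of $H^i$ and $H^i_c$.

\section{Group-theoretic descriptions}\label{Sec:Groups}

The two lemmas of \S\ref{Subsec:Covers} are known; see~\cite{BLLS}. They will be applied to the subgroups constructed in \S\ref{Subsec:Prym}.

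\subsection{Growth in $p$-covers}\label{Subsec:Covers}

\begin{lmm}\label{Lm:Monotone}
Let $q:X'\to X$ be an unramified Galois cover whose group $Q$ is a finite $p$-group. Then $h^i(X',K)\le |Q|\,h^i(X,K)$ for all $K\in D^b_c(X)$ and all $i$.
\end{lmm}

\begin{proof}
We have $H^i(X',K)=H^i(X,K\otimes q_*\F)$. The only simple $\F[Q]$-module is the trivial one, so $q_*\F$ is an iterated extension of $|Q|$ constant sheaves. The long exact sequences give the bound.
\end{proof}

Fix $h\ge1$. For $k\ge2$, set
\begin{gather*}
G_k=\ker\big(\Sp_{2h}(\Z_p)\to\Sp_{2h}(\Z/p^k)\big),\qquad G=G_2,\qquad N_k=[G:G_k],\\
\La_k=\F[G/G_k],\qquad \La=\varprojlim\La_k .
\end{gather*}
We call a sequence of vector spaces $(V_k)$ \textsf{negligible} if $\dim V_k=O(N_k/p^k)$.

The group $G$ is uniform, so $\La$ is a Noetherian domain. The rank of a $\La$-module is its dimension after extension to the skew field of fractions. A theorem of Harris (see~\cite[Theorem~2.1]{BLLS}) states that every finitely generated left $\La$-module $M$ satisfies
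\begin{equation}\label{Eqn:Harris}
\dim(\La_k\otimes_\La M)=\rk(M)\,N_k+O(N_k/p^k).
\end{equation}

\begin{lmm}\label{Lm:Iwasawa}
Let $C_\bullet$ be a complex of finitely generated free left $\La$-modules. If $\varprojlim_k H_i(\La_k\otimes_\La C_\bullet)=0$, then $H_i(\La_k\otimes_\La C_\bullet)$ is negligible.
\end{lmm}

\begin{proof}
Inverse limits of finite groups are exact, hence $H_i(C_\bullet)=0$. Let $M_a$ be the cokernel of $C_{a+1}\to C_a$. The exact sequence
$$0\lra H_i(C_\bullet)\lra M_i\lra C_{i-1}\lra M_{i-1}\lra0$$
gives $\rk M_i-\rk C_{i-1}+\rk M_{i-1}=0$. Cokernels commute with tensor products, so the same sequence for $\La_k\otimes C_\bullet$ gives
$$\dim H_i(\La_k\otimes C_\bullet)=\dim(\La_k\otimes M_i)-N_k\rk C_{i-1}+\dim(\La_k\otimes M_{i-1}).$$
Now apply (\ref{Eqn:Harris}).
\end{proof}

\subsection{Prym levels}\label{Subsec:Prym}

Let $\Sigma$ be a closed oriented surface of genus $g$ with $n$ marked points. Let $\Sigma^\circ$ be the complement of these points and $\pi=\pi_1(\Sigma^\circ)$. A simple closed curve in $\Sigma^\circ$ is \textsf{essential} if it bounds no disk with at most one marked point. Each subgroup $\pi'\subset\pi$ of finite index determines a branched cover $\Sigma'\to\Sigma$ by a closed surface.

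\begin{lmm}\label{Lm:Cover}
There is a characteristic subgroup $\pi'$ of $\pi$, of $p$-power index and contained in $\pi^p[\pi,\pi]$, such that
\begin{enumerate}
\item $\Sigma'$ has genus at least $2$ and is ramified over every marked point;
\item each component of the preimage of each essential curve is non-zero in $H_1(\Sigma';\Z)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The group $\pi$ is residually $p$. So we can take for $\pi'$ a proper term of its derived $p$-series such that the loops around the marked points have order at least $4$ in $\pi/\pi'$. Since $2g-2+3n/4>0$, the Riemann--Hurwitz formula gives (1).

Let $\alpha$ be an essential curve. By pushing homology classes forward, it suffices to verify (2) for $\alpha$ on some cover dominated by $\Sigma'$. If $\alpha$ is non-separating, we take $\Sigma$ itself.

Otherwise, $\alpha$ cuts $\Sigma$ into pieces $S_1$ and $S_2$. Each has positive genus or at least two marked points. Hence for $a=1,2$, there is a surjection $\varphi_a:H_1(\Sigma^\circ)\to\F$ that vanishes on the loops in $S_{3-a}$. Consider the cover defined by $(\varphi_1,\varphi_2)$, which is dominated by $\Sigma'$. Each $S_a$ has $p$ preimage components, and $\alpha$ has $p^2$ lifts. Exactly one lift joins any given component over $S_1$ to any given component over $S_2$. The complete bipartite graph $K_{p,p}$ has no separating edge, so no lift of $\alpha$ separates.
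\end{proof}

Fix such a cover. Let $h$ be its genus and $H=\pi/\pi'$ its deck group. Choose a symplectic basis of $H_1(\Sigma';\Z)$, and write $\Sp[m]\subset\Sp_{2h}(\Z)$ for the principal congruence subgroup of level $m$. We use two classical facts. The group $\Sp[m]$ is torsion-free for $m\ge3$, and a finite group of homeomorphisms of a closed surface of genus at least $2$ acts faithfully on $H_1$.

Since $\pi'$ is characteristic, every homeomorphism representing an element of $\Mod[p]$ lifts to $\Sigma'$. Let $S\subset\Sp_{2h}(\Z)$ be the group of automorphisms induced by all these lifts. It contains $H$ as a normal subgroup. Isotopies lift, so we obtain a surjection
\begin{equation}\label{Eqn:Lift}
\Mod[p]\lra S/H.
\end{equation}
For $k\ge2$, let $S_k=S\cap\Sp[p^k]$. The \textsf{Prym level subgroup} $\De_k$ is the preimage of $S_kH/H$ under (\ref{Eqn:Lift}). As $S_2\cap H=1$, there is a homomorphism
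\begin{equation}\label{Eqn:rho}
\rho:\De_2\lra S_2H/H\cong S_2\subset\Sp[p^2],\qquad\text{with}\quad\De_k=\rho^{-1}(\Sp[p^k]).
\end{equation}

\begin{lmm}\label{Lm:Prym}
The $\De_k$ form a $p$-chain in $\Mod[p]$, and $\De_2$ is torsion-free.
\end{lmm}

\begin{proof}
For the first claim, it suffices to show that $S/S_k$ is a $p$-group. Each element of $S$ is induced by an automorphism of $\pi$ that is trivial on $\pi/\pi^p[\pi,\pi]$. The latter is the Frattini quotient of the finite $p$-group
$$\pi\big/(\pi')^{p^k}[\pi',\pi'].$$
By Burnside's theorem, the automorphism has $p$-power order on this $p$-group. It therefore has $p$-power order on the subquotient $H_1(\Sigma';\Z/p^k)$.

Next, let $f\in\De_2$ have finite order. By Nielsen's theorem, it is represented by a homeomorphism of finite order. One of its lifts has finite order and acts on homology by $\rho(f)\in\Sp[p^2]$. By the two facts above, this lift is the identity. Hence $f=1$.
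\end{proof}

\begin{lmm}\label{Lm:Twist}
Let $T\in\De_2$ be a non-empty product of positive powers of Dehn twists along disjoint essential curves. Then $\rho(T)\ne1$.
\end{lmm}

\begin{proof}
Some power $T^m$ lifts to a product $\prod_\beta T_\beta^{b_\beta}$ of Dehn twists, where $\beta$ runs over the components of the preimages of the curves and all $b_\beta>0$. This lift acts on $H_1(\Sigma';\Z)$ by
$$\tau(x)=x+\sum_\beta b_\beta\langle x,\beta\rangle\beta .$$
The curves $\beta$ are disjoint, so $(\tau-1)^2=0$. Moreover,
$$\langle x,\tau(x)-x\rangle=\sum_\beta b_\beta\langle x,\beta\rangle^2$$
is not identically zero, by Lemma~\ref{Lm:Cover}(2). Thus $\tau$ has infinite order and does not belong to $H$. So $T^m$ has non-trivial image under (\ref{Eqn:Lift}).
\end{proof}

\section{Generic vanishing on the moduli of abelian varieties}\label{Sec:Siegel}

In this section $h\ge1$ is arbitrary. Let $\fH$ be the Siegel upper half space of genus $h$, and set
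$$\cA_k=\fH/\Sp[p^k]\quad(k\ge2),\qquad \cA=\cA_2.$$
Then $\cA_k\to\cA$ is an unramified Galois cover with group $G/G_k$. Let $\cA^*$ be the Satake compactification of $\cA$. We bound the compactly supported cohomology of $\cA_k$ in \S\ref{Subsec:Infinite} and compare it with the ordinary cohomology in \S\ref{Subsec:Boundary}.

\subsection{Infinite level}\label{Subsec:Infinite}

Fix $\ell\ge3$ prime to $p$. Let $Z_k$ be the Satake compactification of $\fH/\Sp[\ell p^k]$.

\begin{thm}[Scholze~\cite{S4}, Reinecke~\cite{Re}]\label{Thm:Perfectoid}
Let $\cG$ be a constructible sheaf on $Z_2$ whose support has dimension at most $s$. Then $\varinjlim_k H^i(Z_k,\cG)=0$ for $i>s$.
\end{thm}

\begin{proof}
We recall how this follows from Scholze's theorems. Choose an isomorphism of $\C$ with $\C_p$ and pass to \'etale cohomology. By~\cite[Theorem~3.1.2]{S4}, there is a perfectoid space $Z_\infty\sim\varprojlim Z_k^{\rm ad}$. By~\cite[Theorem~3.13]{S3}, the maps
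$$H^i(Z_k,\cG)\otimes\cO_{\C_p}/p\lra H^i_{\text{\'et}}(Z_k^{\rm ad},\cG\otimes\cO^+/p)$$
are almost isomorphisms. As in the proof of~\cite[Theorem~4.2.1]{S4}, the colimit of the targets is $H^i_{\text{\'et}}(Z_\infty,\cG\otimes\cO^+/p)$, by~\cite[Corollary~7.18]{S1}. It is enough to show that this group is almost zero for $i>s$.

Let $\nu$ be the projection from the \'etale site of $Z_\infty$ to its underlying topological space. The stalk of $R^a\nu_*(\cG\otimes\cO^+/p)$ at a point is the cohomology of $\cG\otimes\cO^+/p$ on $\operatorname{Spa}(L,L^+)$, where $L$ is the completed residue field. This field is perfectoid. The restriction of $\cG$ is pulled back from $\operatorname{Spec}L$, so it is a local system. By~\cite[Lemma~4.12]{S2}, the stalk is almost zero for $a>0$.

Let $W_k\subset Z_k$ be the preimage of the closure of the support of $\cG$. The transition maps are finite, so $\dim W_k\le s$. The sheaf $\nu_*(\cG\otimes\cO^+/p)$ is supported on the closed subset $\varprojlim|W_k^{\rm ad}|$. This is a spectral space of Krull dimension at most $s$. By~\cite{Sche}, it has no cohomology above degree $s$.
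\end{proof}

\begin{prp}\label{Prp:Compact}
Let $\cF$ be a constructible sheaf on $\cA$ whose support has dimension at most $s$. Then $H^i_c(\cA_k,\cF)$ is negligible for $i>s$.
\end{prp}

\begin{proof}
Set $E^i(\cF)=\varinjlim_kH^i_c(\cA_k,\cF)$. We first show that
\begin{equation}\label{Eqn:Colimit}
E^i(\cF)=0\qquad\forall\ i>s.
\end{equation}
The pullback of $\cA_k$ along the finite unramified cover $q:\fH/\Sp[\ell p^2]\to\cA$ is $\fH/\Sp[\ell p^k]$. Theorem~\ref{Thm:Perfectoid}, applied to the extension of $q^*\cF$ by zero, thus gives $E^i(q_*q^*\cF)=0$ for $i>s$. The trace $q_*q^*\cF\to\cF$ is surjective. Its kernel $\cF'$ is constructible with support of dimension at most $s$. Therefore $E^i(\cF)$ injects into $E^{i+1}(\cF')$ for $i>s$. Iterating until the degree exceeds $2\dim\cA$ proves (\ref{Eqn:Colimit}).

Choose a finite triangulation of $\cA^*$ such that $\cA$ is a union of open simplices, on each of which $\cF$ is constant. Lift these simplices to $\fH$ and to each $\cA_k$. The groups $H^\bullet_c(\cA_k,\cF)$ are computed by the cellular complex whose term of degree $a$ is $\bigoplus_\sigma\cF_\sigma$, summed over the open $a$-simplices of $\cA_k$.

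Let $\widetilde C_a=\bigoplus_\sigma\cF_\sigma^\vee$, summed over the open $a$-simplices of $\fH$, with the dual differentials. This is a complex of finitely generated free modules over the group algebra of $\Sp[p^2]$. Extend scalars to $\La$ and call the result $C_\bullet$. Then
$$H_i(\La_k\otimes_\La C_\bullet)=H^i_c(\cA_k,\cF)^\vee,$$
and the projections $\La_{k+1}\to\La_k$ induce the duals of the pullback maps. The proposition now follows from (\ref{Eqn:Colimit}) and Lemma~\ref{Lm:Iwasawa}.
\end{proof}

\subsection{The boundary}\label{Subsec:Boundary}

\begin{prp}\label{Prp:Boundary}
For every $K\in D^b_c(\cA)$ and every $i$, the kernel and the cokernel of $H^i_c(\cA_k,K)\to H^i(\cA_k,K)$ are negligible.
\end{prp}

\begin{proof}
Let $\cR_k$ be the direct image on $\cA$ of the constant sheaf of $\cA_k$. It is a local system with fiber $\La_k$. With $\iota:\cA\to\cA^*$ the inclusion, the cone of $R\Ga_c(\cA_k,K)\to R\Ga(\cA_k,K)$ is
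$$B_k(K)=R\Ga\big(\cA^*\setminus\cA,\;R\iota_*(K\otimes\cR_k)\big).$$
We must show that its total cohomology is negligible. The complexes $K$ with this property form a triangulated subcategory.

The category $D^b_c(\cA)$ is generated by the complexes $Ru_*\cL$, where $u:U\to\cA$ is the inclusion of a smooth connected locally closed subvariety and $\cL$ is a local system. Indeed, given $K$, choose a smooth dense open subset $U$ of its closed support on which the cohomology sheaves are locally constant. The cone of $K\to Ru_*u^*K$ has smaller support, so we may use induction. We can therefore assume $K=Ru_*\cL$.

By resolution of singularities, there is a smooth projective compactification $w:U\to Y$ with simple normal crossing boundary such that $u$ extends to $f:Y\to\cA^*$, and such that
$$D=f^{-1}(\cA^*\setminus\cA)$$
is a union of boundary components. Since $f$ is proper,
\begin{equation}\label{Eqn:Bk}
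B_k(K)=R\Ga\big(D,\;Rw_*(\cL\otimes u^*\cR_k)\big).
\end{equation}

Let $y\in D$ lie on exactly $r$ boundary components. The stalk of $R^aw_*(\cL\otimes u^*\cR_k)$ at $y$ is
$$H^a(\Z^r,V_k),\qquad V_k=V\otimes\La_k,$$
where $\Z^r$ is the local fundamental group and $V$ is a fiber of $\cL$. Let $t\in\Z^r$ be the meridian of a component of $D$ through $y$, and let $\gamma\in\Sp[p^2]$ be its image.

We claim that $\gamma\ne1$. Otherwise, a small punctured disk transverse to this component at a general point would lift to $\fH$. Realize $\fH$ as the set of symmetric matrices of operator norm less than $1$. The lift is bounded, so it extends over the center. By the maximum principle, the center is mapped into $\fH$. This contradicts $f(D)\subset\cA^*\setminus\cA$. Hence $\gamma$ has infinite order.

Let $m$ be the order of the finite group $\operatorname{GL}(V)$. Write $\gamma^m=1+p^bA$ with $b\ge2$ and $A\not\equiv0\bmod p$. For $k\ge b$, the order of $\gamma^m$ in $G/G_k$ is $p^{k-b}$. Thus $t^m$ permutes a basis of $V_k$ in cycles of length $p^{k-b}$. The invariants and the coinvariants of $t$ on $V_k$ then have dimension at most $p^{b-k}N_k\dim V$. The Hochschild--Serre spectral sequence for $\Z t\subset\Z^r$ gives
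$$\sum_a\dim H^a(\Z^r,V_k)\le 2^r\,p^{b-k}N_k\dim V.$$

So the stalks along $D$ are negligible. For every $k$, the sheaves $R^aw_*(\cL\otimes u^*\cR_k)$ are locally constant on the strata of the normal crossing divisor. Fix one finite triangulation of $D$ compatible with these strata. The dimension of the total cohomology of (\ref{Eqn:Bk}) is at most the sum, over the simplices and over $a$, of the dimensions of the stalks. This completes the proof.
\end{proof}

\subsection{Perverse sheaves}\label{Subsec:Perverse}

\begin{thm}\label{Thm:Siegel}
Let $P$ be a perverse sheaf on $\cA$. Then $H^i(\cA_k,P)$ is negligible for every $i\ne0$.
\end{thm}

\begin{proof}
The support of $\mathcal H^{-s}(P)$ has dimension at most $s$. By Proposition~\ref{Prp:Compact} and the spectral sequence
$$H^a_c\big(\cA_k,\mathcal H^{-s}(P)\big)\Longrightarrow H^{a-s}_c(\cA_k,P),$$
the spaces $H^i_c(\cA_k,P)$ are negligible for $i>0$. By Proposition~\ref{Prp:Boundary}, so are the spaces $H^i(\cA_k,P)$ for $i>0$.

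The Verdier dual $\mathbb DP$ is also perverse, and $H^{i}(\cA_k,P)$ is dual to $H^{-i}_c(\cA_k,\mathbb DP)$. This settles the case $i<0$.
\end{proof}

\subsection{Two simple examples}\label{Subsec:Example}

Let $h=1$. Then $\cA_k$ is the modular curve of level $p^k$, and $N_k=p^{3(k-2)}$. The number of cusps is $c_k=\frac12p^{2k}(1-p^{-2})$. The kernel of $H^1_c(\cA_k,\F)\to H^1(\cA_k,\F)$ has dimension $c_k-1$. So the rate in Proposition~\ref{Prp:Boundary} cannot be improved in general.

Next, let $h\ge2$ and $e=\dim\cA$. Let $X\subset\cA$ be the complement of a point. Its preimage $X_k$ is the complement of $N_k$ points in the non-compact manifold $\cA_k$. Hence
$$h^{2e-1}(X_k,\F)=h^1_c(X_k,\F)\ge N_k,$$
although $2e-1\ne e$. A variety that is only quasi-finite over $\cA$ can thus have linear growth outside the middle dimension. The Torelli map is only quasi-finite, because the Jacobian does not degenerate when a curve acquires a separating node. This is the reason for passing to $\Sigma'$.

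\section{Comparison with the moduli of curves}\label{Sec:Comparison}

We return to the notation of \S\ref{Subsec:Prym}. In particular, $h$ is again the genus of $\Sigma'$.

A point of $\cT$ is a complex structure on $\Sigma$, up to isotopy fixing the marked points. Pull it back to $\Sigma'$ and take the period matrix. This defines a holomorphic map $\cT\to\fH$, which is equivariant for the homomorphism $\rho$ of (\ref{Eqn:rho}). For each subgroup $\Ga\subset\De_2$ of finite index, it descends to
$$\phi:M(\Ga)\lra\cA.$$

\begin{prp}\label{Prp:Finite}
The map $\phi$ is a finite morphism.
\end{prp}

\begin{proof}
By Borel's theorem~\cite{Bo}, a holomorphic map from a smooth variety to $\cA$ is algebraic.

By Torelli's theorem, the image under $\phi$ determines the covering curve $C'$. The original curve is the quotient of $C'$ by a subgroup of the finite group $\operatorname{Aut}(C')$. By Lemma~\ref{Lm:Cover}(1), its marked points are the branch points. Hence the fibers of $\phi$ are finite.

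It remains to prove that $\phi$ is proper. If it is not, there are a smooth curve $B$, a point $b\in B$, and a morphism $B\setminus\{b\}\to M(\Ga)$ that does not extend over $b$, while its composite with $\phi$ does. The monodromy $T\in\Ga$ around $b$ then satisfies $\rho(T)=1$.

After a finite base change, the family of pointed curves extends to a family of stable pointed curves. The central fiber is singular. Otherwise the morphism would extend, because $M(\Ga)$ is finite over $\cM_{g,n}$. By the Picard--Lefschetz formula, a power of $T$ is a product of positive powers of the Dehn twists along the vanishing cycles. These cycles are disjoint, and they are essential by stability. This contradicts Lemma~\ref{Lm:Twist}.
\end{proof}

\begin{prp}\label{Prp:Comparison}
Let $\Ga\subset\De_2$ be a subgroup of finite index and $P$ a perverse sheaf on $M(\Ga)$. Then
\begin{equation}\label{Eqn:Rate}
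\frac{h^i\big(M(\Ga\cap\De_k),P\big)}{[\Ga:\Ga\cap\De_k]}=O(p^{-k})\qquad\forall\ i\ne0.
\end{equation}
Moreover, the conclusion of Theorem~\ref{Thm:Perverse} holds for every $p$-chain $(\Ga_j)$ in $\Ga$ such that each $\De_k$ contains some $\Ga_j$.
\end{prp}

\begin{proof}
By Proposition~\ref{Prp:Finite}, the direct image $\phi_*P$ is perverse. By (\ref{Eqn:rho}), the cover $M(\Ga)\times_\cA\cA_k$ of $M(\Ga)$ is a disjoint union of copies of $M(\Ga\cap\De_k)$. Its degree is $N_k$. Therefore the left-hand side of (\ref{Eqn:Rate}) equals $h^i(\cA_k,\phi_*P)/N_k$, and (\ref{Eqn:Rate}) follows from Theorem~\ref{Thm:Siegel}.

Fix $k$. For all large $j$, the group $\Ga_j$ is normal of $p$-power index in $\Ga\cap\De_k$. By Lemma~\ref{Lm:Monotone},
$$\limsup_{j\to\infty}\frac{h^i(M(\Ga_j),P)}{[\Ga:\Ga_j]}\le\frac{h^i\big(M(\Ga\cap\De_k),P\big)}{[\Ga:\Ga\cap\De_k]}.$$
Letting $k\to\infty$, we see that the limit is zero for $i\ne0$. The limit for $i=0$ then follows from
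$$\chi(M(\Ga_j),P)=[\Ga:\Ga_j]\,\chi(M(\Ga),P).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and~\ref{Thm:Perverse}]
By Lemma~\ref{Lm:Prym}, each $\Ga\cap\De_k$ is normal of $p$-power index in $\Ga$. It thus contains $\Ga_j$ for all large $j$. So Proposition~\ref{Prp:Comparison} applies to $\Ga'=\Ga\cap\De_2$ and a tail of the chain. Dividing by $[\Ga:\Ga']$ gives Theorem~\ref{Thm:Perverse}.

For Theorem~\ref{Thm:Main}, let $d=3g-3+n$ and take $P=\F[d]$ on $M(\Ga')$. Since $\cT$ is contractible,
$$h^{i-d}(M(\Ga_j),P)=\dim H_i(\Ga_j;\F).$$
Finally, $\chi(M(\Ga'),P)=(-1)^d\,[\Mod:\Ga']\,\chi(\cM_{g,n})$, and this number is non-negative because it is a limit of non-negative numbers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Crl:Cofinal}]
List the subgroups of finite index in $\Mod$ as $\Theta_1,\Theta_2,\ldots$, and set $\Ga_0=\Mod[p]$. Given $\Ga_{j-1}$, take the normal core of $\Ga_{j-1}\cap\Theta_j$ in $\Mod$. The terms of its derived $p$-series are normal in $\Mod$. By Theorem~\ref{Thm:Main}, we can choose one of them as $\Ga_j$ so that all the ratios (\ref{Eqn:growth}) are within $1/j$ of the stated limits.

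Let $t_i$ be the minimal number of generators of the $p$-primary torsion of $H_i(\Ga_j;\Z)$. By the universal coefficient theorem, $t_i+t_{i-1}\le\dim H_i(\Ga_j;\F)$. At least one of $i$ and $i+1$ differs from $3g-3+n$, so $t_i$ is sublinear in the index.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Crl:Sub}]
The direct image of $\F[e]$ under $X\to M(\Ga)$ is perverse, so Theorem~\ref{Thm:Perverse} gives the limits. The variety $X$ has the homotopy type of a finite complex, and $\bigcap\Ga_j=1$. By~\cite{Lu1},
$$b_i^{(2)}(\widetilde X;\Ga)=\lim_{j\to\infty}\frac{\dim H_i(X_j;\Q)}{[\Ga:\Ga_j]}\le\lim_{j\to\infty}\frac{\dim H_i(X_j;\F)}{[\Ga:\Ga_j]}.$$
Hence $b_i^{(2)}(\widetilde X;\Ga)=0$ for $i\ne e$, and the Euler characteristic determines the remaining value. The last statement holds because the projectivized strata are smooth closed substacks of $\cM_{g,n}$; see~\cite{BCGGM}.
\end{proof}

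\begin{rmk}\label{Rmk:Open}
The constant in (\ref{Eqn:Rate}) depends on $\Ga$. If it could be chosen independently of $\Ga$ for the constant sheaf, then Theorem~\ref{Thm:Main} would hold along every chain that is cofinal among all subgroups of finite index. We do not know whether this uniformity holds.
\end{rmk}

\end{document}
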